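# The Noether inequality and the slope inequality in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a canonical model of odd dimension $n\ge 3$ with finitely many non-Gorenstein points and large geometric genus. We prove the optimal inequality
$$\operatorname{vol}(X)\ge \tfrac{n+1}{n}\,p_g(X)-\tfrac{n^2+1}{n},$$
find the optimal second Noether inequality, and determine the non-Gorenstein singularities near equality. In even dimensions we obtain a larger slope. We also find, in every dimension, the optimal uniform slope inequality for stable families with normal Gorenstein general fibre.

## 1. Introduction

A basic problem in the geography of varieties of general type is to bound the canonical volume from below by the geometric genus. Both invariants can be read on the canonical model $X$, where $\operatorname{vol}(X)=K_X^n$ and $p_g(X)=h^0(K_X)$. For surfaces the answer is Noether's inequality $K^2\ge 2p_g-4$. Here is some of the history in higher dimensions.

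1. Kobayashi [Kob] proved $K_X^n\ge 2p_g-2n$ when the canonical map is generically finite, and constructed threefolds with $K^3=\frac43p_g-\frac{10}3$.
2. J. A. Chen, M. Chen and C. Jiang [CCJ] proved $K^3\ge\frac43p_g-\frac{10}3$ for threefolds with $p_g\ge21$, removing the Gorenstein hypothesis of earlier work. The last values of $p_g$ were settled in [CHJ].
3. Hu and Zhang [HZ2] proved, for threefolds with $p_g\ge 11$, that equality forces Gorenstein singularities. They also found the second and third Noether inequalities.
4. Some inequality $\operatorname{vol}\ge a_np_g-b_n$ with $a_n>0$ holds in each dimension [CJ]. With no hypothesis on the singularities, $a_n$ must be doubly exponentially small [ETW].
5. J. A. Chen and Lai [CL] constructed higher-dimensional varieties with $\operatorname{vol}=\frac{n+1}np_g-\frac{n^2+1}n$.

The canonical model of a threefold has only finitely many non-Gorenstein points, that is, points where $K_X$ is not Cartier. The same is true in any dimension if a minimal model has isolated singularities. We treat the higher-dimensional question of [CCJ] for this class.

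**Theorem 1.1.** *For each odd $n\ge3$ there is an integer $p_0(n)$ with the following property. Let $X$ be an $n$-dimensional canonical model with finitely many non-Gorenstein points and $p_g(X)\ge p_0(n)$. Write*
$$K_X^n=\frac{n+1}{n}\,p_g(X)-\frac{n^2+1}{n}+\frac{\varepsilon(X)}n .$$

1. *We have $\varepsilon(X)\ge0$. If $\varepsilon(X)=0$, then $X$ is Gorenstein.*
2. *If $0<\varepsilon(X)<1$, then $\varepsilon(X)=1-\frac1r$ for an integer $r$ prime to $n$ with $2\le r<n$. Moreover, $X$ has exactly one non-Gorenstein point, of type $\frac1r(1,\dots,1,-n)$.*
3. *Each of the values $\varepsilon=0,\frac12,1$ occurs with arbitrarily large $p_g$.*

Thus the second Noether line lies exactly $\frac1{2n}$ above the first. Even dimensions behave differently. Put
$$\lambda_n=\frac{4n-2}{3n-3}.$$

**Theorem 1.2.** *For each even $n\ge4$ there is an integer $p_0(n)$ such that*
$$K_X^n\ge\lambda_n\,(p_g(X)-n-2)$$
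*for every $n$-dimensional canonical model $X$ with finitely many non-Gorenstein points and $p_g(X)\ge p_0(n)$.*

For families, our constants are optimal in both parities.

**Theorem 1.3.** *Let $f:X\to B$ be a fibration from a normal projective $n$-fold, $n\ge3$, to a smooth curve. Assume that $K_{X/B}$ is $\mathbb Q$-Cartier, nef and $f$-ample, and is Cartier along a general fibre. Then*
$$K_{X/B}^n\ge s_n\deg f_*\omega_{X/B},\qquad s_n=\begin{cases}\frac{n+1}n,& n\text{ odd},\\[2pt] \lambda_n,& n\text{ even}.\end{cases}$$
*For every $n$, equality with both sides positive is attained by a KSB-stable family of normal Gorenstein varieties.*

For $n=2$ the formula gives $2$, the uniform constant of Xiao [Xia] and Cornalba–Harris [CH]. For fibred minimal threefolds, the constant $\frac43$ is due to Hu and Zhang [HZ1]. In arbitrary dimension, Codogni, Tasin and Viviani [CTV, Theorem B] obtained the constant $1$ for stable families with Gorenstein general fibre.

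**Remark 1.4.** For $n=3$, Theorem 1.1 recovers the inequalities of [CCJ, HZ2] for large $p_g$. We do not compute $p_0(n)$, and we do not claim that Theorem 1.2 is optimal: our even-dimensional examples are log canonical but not canonical. For $n\ge5$, the hypothesis on the non-Gorenstein locus cannot be dropped, by [ETW, Theorem 4.1].

The proof has two parts. The first difficulty is that the fibres of the canonical map might pass through non-Gorenstein points and have very small degree. For pencils on threefolds, [CCJ, Section 3] removes base points using log canonical thresholds. We extend that idea to bases and fibres of any dimension.

**Theorem 1.5.** *Given $n$ and $c$, there is a constant $c^*$ with the following property. Let $X$ be any $n$-dimensional canonical model, and let $X\dashrightarrow T_0$ be a fibration whose general fibre $F$ satisfies $K_X^{\dim F}\cdot F\le c$. Then there is a fibration $T_0\dashrightarrow T$ such that $X\dashrightarrow T$ is almost holomorphic and its general fibre has volume at most $c^*$.*

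Related results on lifting sections from bounded fibres appear in [CJ, Lac, CLi].

Theorem 1.5 reduces the problem to a morphism onto a curve. In the second part we cut $X$ by canonical sections that vanish to high order on a fibre, and apply adjunction down to the base locus. For threefolds, adjunction on the base curve is a key step in [HZ2]. Fibres of volume one give Theorem 1.1. When $n$ is even they are excluded by parity, and the extremal fibres have volume two.

**Question 1.6.** What is the least possible $p_0(n)$? Which integers $r$ occur in Theorem 1.1(2)?

**Question 1.7.** What is the optimal slope in Theorem 1.2?

## 2. Preliminaries

### 2.1. Notation and conventions

We work over $\mathbb C$. A *canonical model* is a projective variety with canonical singularities and ample canonical divisor. A *fibration* is a dominant rational map with irreducible general fibres, which we identify with their closures. It is *almost holomorphic* if it restricts to a proper morphism between nonempty open subsets. We often omit pullbacks from the notation.

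### 2.2. Weak positivity and boundedness

**Theorem 2.1** ([Cam, Theorem 4.13], [Fjn, Theorem 1.1]). *Let $g:Y\to T$ be a surjective morphism of smooth projective varieties, and let $(Y,\Xi)$ be lc. For sufficiently divisible $a$, the sheaf $g_*\mathcal O_Y(a(K_{Y/T}+\Xi))$ is weakly positive.*

If $T$ is a curve and this sheaf is nonzero, it follows that $K_{Y/T}+\Xi$ is pseudo-effective. For this consequence the pair only needs to be lc on the general fibre: take a log resolution and discard vertical components.

**Theorem 2.2.** *Fix the dimension.*

1. *There is an $m$ such that $|mK|$ is birational on every smooth variety of general type. Canonical models of bounded volume form a bounded family* [HM, Tak, MST].
2. *The anticanonical volumes of $\frac12$-lc Fano varieties are bounded* [Bir, Theorem 1.1].
3. *For a bounded family of canonical models $Y$, there is $\alpha>0$ such that $(Y,\alpha D)$ is lc whenever $0\le D\sim_{\mathbb Q}K_Y$* [Bir, Theorem 1.8].

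### 2.3. Adjunction

We use the following facts from [Kol, Section 4.1]. Let $Y$ be normal, $S$ a prime divisor, and $\Theta\ge0$ a $\mathbb Q$-divisor not containing $S$, with $K_Y+S+\Theta$ $\mathbb Q$-Cartier. On the normalization of $S$,
$$(K_Y+S+\Theta)|_{S^\nu}=K_{S^\nu}+\mathrm{Diff},\qquad \mathrm{Diff}\ge0 .$$
The different is integral where $K_Y+S+\Theta$ is Cartier. The pair is plt near a point of $S$ if $(S^\nu,\mathrm{Diff})$ is klt at all its preimages, and then $S$ is normal there.

A coefficient of the different depends only on the transversal surface germ. It is $1-\frac1r$ for the quotient of $(\mathbb C^2,\text{an axis})$ by a cyclic group of order $r\ge1$ acting freely off the origin. It is $1$ for an $A_1$ cone with two distinct rulings as boundary.

### 2.4. Heights and weighted sections

Let $f:X\to B$ be a surjection from a normal projective variety to a smooth curve, and let $G$ be the class of a fibre. A *polarization* is an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor $L$ that is Cartier over an open subset of $B$. A horizontal subvariety $Y$, or a variety finite over one, has *height* and *degree*
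$$h(Y)=L^{\dim Y}\cdot Y,\qquad \deg Y=L^{\dim Y-1}\cdot G\cdot Y\in\mathbb Z_{>0}.$$

Fix an effective $\mathbb Q$-divisor $P$ of degree one on $B$. We say that a section $x$ of $L$ has *weight* $\mu\ge 0$ if $D_x=\operatorname{div}(x)-\mu f^*P$ is effective. If $x$ does not vanish on $Y$, then
$$h(Y)=\mu\deg Y+L^{\dim Y-1}\cdot D_x|_Y. \tag{2.1}$$
Sections are *independent* if they are linearly independent over $\mathbb C(B)$.

**Lemma 2.3.** *Let $P$ be a point, and let $V$ be a space of sections of a divisor on $X$, of rank $\rho$ over $\mathbb C(B)$. Then $V$ contains $\rho$ independent sections whose weights are integers with sum at least $\dim V-\rho$.*

*Proof.* Let $V_a\subset V$ consist of the sections vanishing on $af^*P$, and let $r_a$ be its rank over $\mathbb C(B)$. Then $\dim V_a/V_{a+1}\le r_a$. Choose independent sections successively from the $V_a$, with $a$ decreasing. Their weights satisfy $\sum(\mu_i+1)=\sum_{a\ge0}r_a\ge\dim V$. ∎

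### 2.5. An inequality for polarized fibrations

For Cartier $L$, the next lemma is a form of the sectional genus inequality studied by Fukuma [Fuk]. We need it for $\mathbb Q$-divisors. The use of basis type divisors follows Codogni and Patakfalvi [CPa].

**Lemma 2.4.** *Let $Y\to B$ be as above, with $Y$ normal of dimension $m$ and polarized by $L$. Then $(K_{Y/B}+(m-1)L)\cdot L^{m-1}\ge0$. Consequently, if $K_{Y/B}+\Theta\equiv aL-wG$, then*
$$(a+m-1)\,h(Y)\ge w\deg Y+\Theta\cdot L^{m-1}. \tag{2.2}$$

*Proof.* By Stein factorization and Hurwitz's formula, we may assume that the fibres are connected and $m\ge2$. Let $F$ be a general fibre of a resolution of $Y$.

Suppose that $H^0(K_F+tL)\ne0$ for some integer $1\le t\le m-1$. Represent $tL$ by a general boundary. Theorem 2.1 shows that $K_{Y/B}+tL$ is pseudo-effective, which suffices.

Otherwise, Fujita's theorem [Fjt, Theorem 2.2] gives a birational morphism $F\to\mathbb P^{m-1}$ pulling $\mathcal O(1)$ back to $L$. Since $L$ is ample, the general fibre of $Y$ is $(\mathbb P^{m-1},\mathcal O(1))$.

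Apply Lemma 2.3 to $H^0(kL)$, with $k$ large and divisible. We get $N=\binom{k+m-1}{m-1}$ independent sections $x_i$, of weights $\mu_i$. Put
$$D_k=\frac1{kN}\sum D_{x_i}\equiv L-w_kG,\qquad w_k=\frac1{kN}\sum\mu_i .$$
Riemann–Roch gives $\liminf w_k\ge h(Y)/m$.

On a general fibre, $D_k$ is a divisor of basis type. As $k\to\infty$, the least log canonical threshold of such divisors tends to $\delta(\mathbb P^{m-1},\mathcal O(1))=m$ [BJ]. Fix a small rational $\eta>0$. For large $k$, the sum of $(m-\eta)D_k$ and a general boundary in the class $\eta L$ is lc on the general fibre, and is anticanonical there. Hence $K_{Y/B}+mL-(m-\eta)w_kG$ is pseudo-effective. Intersect with $L^{m-1}$, and let $k\to\infty$ and $\eta\to0$. ∎

## 3. Some properties of fibrations with fibres of bounded degree

*Proof of Theorem 1.5.*

**Step 0.** Setting.

Take $m$ as in Theorem 2.2(1). A subsystem of $|mK_X|$ defines a map $\psi:X\dashrightarrow\mathbb P^{n+1}$ that is birational onto its image. On a resolution $\pi:W\to X$, write $mK_W\sim H+\Phi$, where $H=\psi^*\mathcal O(1)$ and $\Phi\ge0$.

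Call a fibration *$e$-bounded* if the images under $\psi$ of its general fibres have degree at most $e$. Since $H\le m\pi^*K_X$, the given fibration is $e$-bounded for an integer $e=e(n,c)$. The general fibres of an $e$-bounded fibration are of general type and birational to hypersurfaces of degree at most $e$, so their volumes are bounded. By induction on the dimension of the base, it suffices to prove the following.

> An $e$-bounded fibration $X\dashrightarrow T$ is either almost holomorphic, or becomes $e'(n,e)$-bounded after composition with a fibration $T\dashrightarrow T_1$, where $\dim T_1<\dim T$.

We may assume that $0<\dim T<n$. A variety of degree at most $e$ is cut out set-theoretically by forms of degree $e$. Restricting these forms to the fibres therefore maps $T$ birationally onto a subvariety of the Grassmannian of rank $N$ quotients of $H^0(\mathbb P^{n+1},\mathcal O(e))$. Here $N\le N_0=\binom{n+1+e}{e}$.

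Choose smooth projective models on which this map and $f:W\to T$ are morphisms. By [Vie, Lemma 7.3], we may assume that every divisor of $W$ whose image in $T$ has codimension at least two is $\pi$-exceptional. We may also assume that the general fibre $G_t$ has a morphism to its canonical model $G_t^c$.

Let $\mathcal V$ be the tautological quotient on $T$. Then $A=\det\mathcal V$ is free and big, and there is a surjection $f^*\mathcal V\to\mathcal O_W(eH)$. By Theorem 2.2 there is a rational $\theta=\theta(n,e)>0$ such that
$$\bigl((G_t^c)^N,\theta D\bigr)\ \text{ is lc whenever }\ 0\le D\sim_{\mathbb Q}emK_{(G_t^c)^N}. \tag{3.1}$$
Put $\eta=\theta/(2N_0)$.

**Step 1.** Suppose that $K_T+\eta A$ is not pseudo-effective.

Represent $\eta A$ by a smooth divisor with coefficient at most $\frac12$. By [BCHM], the minimal model program for this pair ends with a Mori fibre space $T'\to T_1$. Its general fibre $R$ is a $\frac12$-lc Fano variety on which $-K_R-\eta A'$ is ample, where $A'$ is the transform of $A$.

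By Theorem 2.2(2), the image of $R$ in the Grassmannian has bounded degree, so it lies in a bounded family. The variety swept out by the $\psi(G_t)$, $t\in R$, then has bounded degree too. This is the second alternative.

**Step 2.** Suppose that $K_T+\eta A$ is pseudo-effective. Then $NK_T+\theta A$ is big. We apply Viehweg's fibre product method [Vie].

Let $T^\circ\subset T$ be an open set, with complement of codimension at least two, over which $f$ is flat. Over $T^\circ$, the $N$-fold fibre product of $W$ is integral and Gorenstein. Let $g:Y\to T$ be a resolution of its closure, with projections $p_i:Y\to W$. The map $\det\mathcal V\to\mathcal V^{\otimes N}$, together with the divisors $e\,p_i^*\Phi$, gives an effective divisor
$$\Gamma\sim em\sum p_i^*K_W-g^*A .$$
We may assume that it has simple normal crossing support. Let $\Xi$ be obtained from $\theta\Gamma$ by truncating the coefficients at $1$.

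For sufficiently divisible $a$, put $\mathcal F=f_*\mathcal O_W(a(1+\theta em)K_W)$. After removing a set of codimension two from $T^\circ$, duality and flat base change give an inclusion over $T^\circ$:
$$g_*\mathcal O_Y(a(K_{Y/T}+\Xi))\otimes\mathcal O_T(a(NK_T+\theta A))\subset\mathcal F^{\otimes N}. \tag{3.2}$$

This inclusion is generically an equality. Indeed, for $\nu:Y_t\to(G^c_t)^N$ we have
$$K_{Y_t}+\theta\Gamma|_{Y_t}=\nu^*\bigl(K+\theta\,\nu_*(\Gamma|_{Y_t})\bigr)+E$$
with $E$ effective and exceptional. By (3.1), $\Xi|_{Y_t}\ge\theta\Gamma|_{Y_t}-E$, so no sections are lost in the truncation.

**Step 3.** Separation of the fibres.

By Theorem 2.1, the left side of (3.2) is a weakly positive sheaf twisted by a big line bundle. Hence there are an integer $s$ and a nonempty open set $U$ such that the sections of $\operatorname{Sym}^s(\mathcal F^{\otimes N})$ over $T^\circ$ take arbitrary values at any two distinct points $t,t'\in U$.

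Multiplication turns these into sections of $\ell K_W$ over $f^{-1}(T^\circ)$, where $\ell=sNa(1+\theta em)$. By the choice of $W$, they extend to sections of $\ell K_X$. Since $a$ is sufficiently divisible, after shrinking $U$, those vanishing on $G_{t'}$ cut on $G_t$ a system $\Lambda$ with free moving part and fixed divisor $\ell K_{G_t/G_t^c}$.

The restriction of $|\ell K_W|$ to $G_t$ lies between $\Lambda$ and $|\ell K_{G_t}|$, so it has the same fixed divisor. As $|\ell K_X|$ is free, this divisor is $\ell K_{W/X}|_{G_t}$. Thus $\Lambda$ is free as a subsystem of $|\ell\pi^*K_X|_{G_t}|$. It follows that $\pi(G_t)\cap\pi(G_{t'})=\emptyset$.

The graph of $X\dashrightarrow T$ has connected fibres over $X$. Each of them meets $U$ in at most one point, so those meeting $U$ are points. By Zariski's main theorem, the fibration is almost holomorphic. ∎

We now use Theorem 1.5 twice to produce a morphism to a curve.

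**Proposition 3.1.** *Let $X$ be an $n$-dimensional canonical model with finitely many non-Gorenstein points. Suppose that $K_X^n\le\frac{14}9p_g(X)$ and that $p_g(X)$ is large in terms of $n$. Then there is a morphism $f:X\to B$ onto a smooth curve, with connected fibres, such that $H^0(K_X)$ has rank at most $n+1$ over $\mathbb C(B)$.*

*Proof.* Write $p=p_g(X)$. Let $X\dashrightarrow\Sigma$ be the Stein factorization of the canonical map, with $\Sigma$ replaced by a smooth model. Let $d=\dim\Sigma$, let $A$ be the pullback of a hyperplane to $\Sigma$, and let $F$ be a general fibre. By Kobayashi's inequality, $d\le n-1$. With $a=A^d$ and $\delta=K_X^{n-d}\cdot F$, we have
$$K_X^n\ge\delta a,\qquad a\ge p-d.$$

**Step 1.** The number $\delta$ is an integer.

Since $\delta\le2$, Theorem 1.5 applies. The resulting base is not a point, because $p$ is large. So $F$ lies in a general fibre of a nonconstant almost holomorphic fibration, and misses the non-Gorenstein points. Hence $\delta$ is a positive integer, and $a\le\frac{14}9p$.

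**Step 2.** If $d\ge2$, a general surface section $S$ of $(\Sigma,A)$ is ruled by curves of degree at most three.

Let $C\subset S$ be a general curve section, of genus $g$. We have $h^0(C,A)\ge p-d+1$. By Clifford's theorem $A|_C$ is nonspecial, so
$$g\le a-p+d\le\tfrac5{14}a+n. \tag{3.3}$$
Therefore $(K_S+\frac14A)\cdot A<0$. The minimal model program for $K_S+\frac14A$ cannot end with $\mathbb P^2$, since that would give $a\le121$. So $S$ has a ruling $S\to B_S$ whose fibres have $A$-degree $e\le7$.

Express $A$ on $S$ as a pullback from a $\mathbb P^1$-bundle minus $\sum m_iE_i$, where the $E_i$ are the total exceptional curves and $0\le m_i\le e$. Then
$$K_{S/B_S}\cdot A+a/e=\sum m_i(1-m_i/e)\ge0 .$$
Hence $2g-2\ge(1-\frac1e)a-2e$. Since $a$ is large, (3.3) forces $e\le3$. Such a ruling is unique, by the Hodge index theorem.

**Step 3.** The ruling extends to a pencil on $\Sigma$.

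Fix $C$. The surface sections containing $C$ are parametrized by $\mathbb P^{d-2}$, and a general one induces a map $C\to B_S$ of degree $e$. There are only countably many possibilities for the subfield $\mathbb C(B_S)\subset\mathbb C(C)$. This is clear for $e=1$ and classical when $B_S$ is irrational. In the remaining cases $g>4$, and the Castelnuovo–Severi inequality gives uniqueness. So the map $C\to B=B_S$ is independent of the general $S$.

A general point of $\Sigma$ lies on exactly one such $S$. The rulings therefore define a fibration $\Sigma\dashrightarrow B$. Let $G_\Sigma$ be a general fibre. On the blow-up of $C$, the strict transform of $G_\Sigma$ is flat over $\mathbb P^{d-2}$ in codimension one, with fibres of degree $e$. If $G_\Sigma$ contained $C$, the fibres over some divisor of $\mathbb P^{d-2}$ would contain $C$, whose degree is $a>e$. Hence $C\not\subset G_\Sigma$, and $A^{d-1}\cdot G_\Sigma=C\cdot G_\Sigma=e$.

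It follows that $H^0(K_X)$ has rank $\rho\le d-1+e\le n+1$ over $\mathbb C(B)$. If $d=1$, we take $B=\Sigma$, and $\rho=1$.

**Step 4.** The pencil is a morphism on $X$.

By Lemma 2.3, applied on a resolution, some canonical section has weight at least $(p-\rho)/\rho$. So the general fibre of $X\dashrightarrow B$ has $K_X$-degree at most $2(n+1)$. By Theorem 1.5 the map is almost holomorphic. An almost holomorphic map to a curve is a morphism. ∎

## 4. Proof of theorems

### 4.1. Setting

Throughout this section, $f:X\to B$ is a morphism with connected fibres from a normal projective $n$-fold, $n\ge3$, to a smooth curve. We are given a polarization $L$ and a vertical $\mathbb Q$-divisor $\Delta\ge0$ such that $K_{X/B}+\Delta$ is $\mathbb Q$-Cartier and
$$K_{X/B}+\Delta\equiv L+\kappa G .$$
We are also given independent sections $x_1,\dots,x_\rho$ of $L$, with rational weights $\mu_1\ge\dots\ge\mu_\rho\ge0$. Put $D_i=D_{x_i}$ and $\mu=\sum\mu_i$, and set $\mu_i=0$ for $i>\rho$.

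This setting is preserved by finite base change and normalization, with the conductor added to $\Delta$. The numbers $L^n,\mu_i,\kappa$ are all multiplied by the degree. In Subsections 4.3 and 4.4 we make such base changes freely. In particular, the finitely many horizontal subvarieties used there may be assumed to have geometrically irreducible generic fibres.

Let $d-1$ be the dimension of the image of the generic fibre $X_\eta$ under the $x_i$. Let $M$ be the moving part of this system on a resolution of $X_\eta$, and put
$$c_i=L^{n-1-i}\cdot M^i\quad(0\le i\le d-1),\qquad c_d=0,\qquad c=c_0,\qquad e=c_{d-1}.$$
The positive integers $c_0\ge\dots\ge c_{d-1}$ form a log-concave sequence. Also $e\ge\rho-d+1$, since $e$ is a multiple of the degree of the image.

If the base ideal $\mathfrak b$ on $X_\eta$ defines a locus of codimension $k$, then
$$c_0=\dots=c_{k-1},\qquad c_{k-1}-c_k=\sum_Z\operatorname{mult}_Z(\mathfrak b)\deg Z. \tag{4.1}$$
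The sum runs over the components of codimension $k$, and $\operatorname{mult}$ is the Hilbert–Samuel multiplicity. We identify $Z$ with its closure in $X$.

**Lemma 4.1.** *In each case below, the base locus on $X_\eta$ has a unique component $Z$ of maximal dimension, and $\deg Z=1$. Its completed local ring $R=\widehat{\mathcal O}_{X,Z}$, with coefficient field $\mathbb K\supset\mathbb C(B)$, is as follows.*

1. *If $c=1$, then $\rho=d\le n-1$ and $R=\mathbb K[[x_1,\dots,x_d]]$.*
2. *If $c=2$ and $e=1$, then $\rho=d\ge2$ and $R$ is the power series ring in $d-1$ of the $x_i$.*
3. *If $c=2$ and the image is a quadric $Q=0$, then $\rho=d+1\le n$ and $R=\mathbb K[[x_1,\dots,x_{d+1}]]/(Q)$.*

*Proof.* In (1) and (3), $c_0=\dots=c_{d-1}$. If the base locus were empty, $X_\eta$ would be finite and birational over a projective space or a normal quadric, hence isomorphic to it. This contradicts the ampleness of its canonical class. So $k=d\le n-1$. In (2), log-concavity gives $c_{d-2}=2$, so $k=d-1$.

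The normal domain $R$ is finite over the power series ring in $k$ general linear combinations of the $x_i$, and its rank is $\operatorname{mult}_Z(\mathfrak b)$. In (1) and (2) this rank is one by (4.1), which proves both statements.

In (3), $Q$ is geometrically irreducible, so it has rank at least three. If the multiplicity were one, $R$ would be regular of dimension $d$ with maximal ideal $\mathfrak b$. The linear terms of the $x_i$ would then give a hyperplane contained in the quadric, which is impossible. So the multiplicity is two. The normal ring $\mathbb K[[x_1,\dots,x_{d+1}]]/(Q)$ embeds in $R$ and also has rank two, so it equals $R$. ∎

### 4.2. Case $c=1$

Put $(Y_0,\Theta_0)=(X,\Delta)$. Inductively, $D_i|_{Y_{i-1}}$ has a single horizontal component, which has degree one and contains $Z$. Let $Y_i$ be its normalization. By Lemma 4.1(1), this component has coefficient one in $\Theta_{i-1}+D_i$, and the different $\Theta_i$ is zero near the generic point of $Z$. So the construction continues up to $i=\rho$, and
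$$K_{Y_\rho/B}+\Theta_\rho\equiv(\rho+1)L-(\mu-\kappa)G .$$
Now (2.1) and (2.2) give
$$L^n\ge\mu+h(Y_\rho),\qquad n\,h(Y_\rho)\ge\mu-\kappa+\Theta_\rho\cdot L^{n-\rho-1}. \tag{4.2}$$

**Proposition 4.2.** *Let $X$ be a canonical model with $p_g(X)>0$ and finitely many non-Gorenstein points. Suppose that it has a morphism onto a curve $B$ whose general fibre is connected and has volume one. Then statements (1) and (2) of Theorem 1.1 hold for $X$.*

*Proof.* **Step 1.** The inequality.

Take $L=K_X$, $\Delta=0$ and $\kappa=2-2g(B)$. Choose the $x_i$ by Lemma 2.3, so that $\mu\ge p_g-\rho\ge p_g-n+1$. By (4.2),
$$\varepsilon(X)\ge(n+1)(\mu-p_g+n-1)+2g(B)+\Theta_\rho\cdot L^{n-\rho-1}\ge0 .$$
Assume from now on that $\varepsilon(X)<1$. Then $\rho=n-1$, $\mu=p_g-n+1$ and $B=\mathbb P^1$. The curve $Y_{n-1}$ is a section, and $\deg\Theta_{n-1}<1$. Denote its image in $Y_i$ by $\Gamma_i$.

**Step 2.** We prove by descending induction on $i$ that:

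- (a) the common support of $D_{i+1},\dots,D_{n-1}$ on $Y_i$ is $\Gamma_i$;
- (b) $(Y_i,\Theta_i)$ is klt near $\Gamma_i$;
- (c) for $i<n-1$, the divisor $D_{i+1}|_{Y_i}$ is prime; near $\Gamma_i$ it is normal and $\Theta_i=0$.

The case $i=n-1$ is clear. For $i<n-1$, write $D_{i+1}|_{Y_i}=S+V$ with $S$ horizontal and $V$ vertical. By (a) for $i+1$, the preimage of $\Gamma_i$ in $Y_{i+1}=S^\nu$ is $\Gamma_{i+1}$. So $(Y_i,\Theta_i+S+V)$ is plt near $\Gamma_i$, by inversion of adjunction.

The divisors $\Theta_i$ and $V$ are integral, because $K_X$ and the $D_j$ are Cartier off a finite set and $\dim Y_i\ge2$. Hence both vanish near $\Gamma_i$, and $S$ is normal there. This proves (b).

Suppose that $V\neq0$, and put $m=\dim Y_i$. We have $(S+V)\cdot V\cdot L^{m-2}=V\cdot L^{m-1}>0$. On a general surface section, a vertical divisor has nonpositive square. So $S\cap\operatorname{Supp}V$ has a component of dimension $m-2$. The $m-2$ divisors $D_{i+2},\dots,D_{n-1}$ are ample on fibres, so they have a common point on this component. By (a) for $i+1$, that point lies on $\Gamma_i$, a contradiction. Thus $V=0$, and (a) and (c) follow.

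Both inequalities in (4.2) are now equalities, so
$$\varepsilon(X)=\deg\Theta_{n-1}. \tag{4.3}$$

**Step 3.** The singularities.

Locally $D_i\sim K_X$. So every non-Gorenstein point lies on all the $D_i$, hence on $\Gamma_0$. Take $x\in\Gamma_0$, and let $X'\to X$ be the local index one cover, of degree $r$. The germ $X'$ is Cohen–Macaulay, and the pullback of $D_i$ is Cartier, with an eigenfunction $t_i$ as its equation.

The scheme $t_1=\dots=t_i=0$ is Cohen–Macaulay and is étale over $Y_i$ away from $x$. So it is reduced, and it is normal when $i\le n-2$. For $i=n-2$ and $i=n-1$ we obtain a surface and a curve on it. They form a plt pair, being a cover of a plt pair that is étale in codimension one. Hence the curve is smooth. It follows that $X'$ is smooth, with eigencoordinates $t_1,\dots,t_n$.

The Galois group acts freely off the origin, so $x$ has coefficient $1-\frac1r$ in $\Theta_{n-1}$. The coordinates $t_1,\dots,t_{n-1}$ have the same character, and $t_1\,dt_1\wedge\dots\wedge dt_n$ is invariant. Thus $x$ has type $\frac1r(1,\dots,1,-n)$, and $r$ is prime to $n$. If $r>n$, the generator has age $(r-1)/r<1$, so $x$ is not canonical. Hence $r<n$.

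By (4.3), at most one point has $r>1$, and the proposition follows. ∎

### 4.3. Case $c\ge3$

After a base change, $\mathcal V=\bigoplus\mathcal O_B(\mu_iP)$ is a globally generated bundle of degree $\mu$. The $x_i$ define a morphism $W\to\mathbb P(\mathcal V)$ from a resolution of $X$. Let $M$ now denote the pullback of $\mathcal O(1)$, and write $L=M+E$ with $E\ge0$. Then
$$L^n=T_0+T_1+\dots+T_d,\qquad T_0=L^{n-d}M^d,\qquad T_i=L^{n-i}M^{i-1}E\ge0\quad(i\geq 1).$$
For $Z$ as in (4.1), the effective cycle $M^{k-1}E$ pushes forward with coefficient $\operatorname{mult}_Z(\mathfrak b)$ along $Z$. Therefore
$$T_k\ge\operatorname{mult}_Z(\mathfrak b)\,h(Z). \tag{4.4}$$
These remarks and the next lemma hold for any $c$.

**Lemma 4.3.** *Assume that $d\ge2$, and put $c'=c_{d-2}$. Then*
$$T_0\ge\frac{2e}{e+1}\mu,\qquad L^n\ge\frac{2c'}{c'+1}\mu .$$
*If $c'>e$, then also $T_d\ge\mu-e\mu_1$.*

*Proof.* We use Xiao's method [Xia]. Cut $W$ by $d-2$ general sections of $\mathcal V$ to obtain $Y$. The bundle $\mathcal V'=\mathcal V/\mathcal O^{d-2}$ is nef of degree $\mu$. It maps a general fibre of $Y$ onto an irreducible nondegenerate curve. Put $\langle D,D'\rangle=L^{n-d}\cdot D\cdot D'\cdot Y$.

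Let the Harder–Narasimhan filtration of $\mathcal V'$ have ranks $r_i$ and slopes $\nu_1>\dots>\nu_l\ge0$, and let $M_i$ be the corresponding moving parts on a blow-up of $Y$. The classes $N_i=M_i-\nu_iG$ are nef. The numbers $d_i=\langle N_i,G\rangle$ satisfy $d_i\ge r_i-1$ and $d_l=e$.

Let $N=N_{l+1}$ be either $M$ or $L$, with $\nu_{l+1}=0$ and $d_{l+1}=\langle N,G\rangle$. Summing the differences $\langle N_{i+1},N_{i+1}\rangle-\langle N_i,N_i\rangle$ gives
$$\langle N,N\rangle\ge\sum_{i=1}^l(d_i+d_{i+1})(\nu_i-\nu_{i+1})\ge2\mu-\nu_1-\nu_l+(d_{l+1}-e)\nu_l .$$
For $N=M$, combine this with $T_0=\langle N_l,M\rangle+e\nu_l\ge e(\nu_1+\nu_l)$ to get the first inequality. This also gives the second if $c'=e$. If $c'>e$, take $N=L$ and use $L^n\ge\langle L,L\rangle\ge c'\nu_1$.

For the last assertion, push the effective cycle $L^{n-d}E$ to $\mathbb P(\mathcal V)$. It has dimension $d-1$ and degree $c'-e\ge1$ on a fibre. Cut each horizontal component $d-1$ times, each time by a coordinate $x_i$ that does not vanish on it. Along any chain of components these coordinates are distinct. As in (2.1), $T_d$ is therefore at least the sum of the $d-1$ smallest weights. That sum is at least $\mu-(\rho-d+1)\mu_1\ge\mu-e\mu_1$. ∎

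**Proposition 4.4.** *If $c=3$, then $L^n\ge\frac75\mu$. If $c\ge4$, then $L^n\ge\frac{14}9\mu$.*

*Proof.* By (2.1), $L^n\ge c\mu_1$. This settles the case $d=1$. If $c'\ge4$, use the second inequality of Lemma 4.3. It also suffices if $c'=e$, since then $c=c'$ by log-concavity.

In the remaining case $e<c'\le3$, and
$$L^n\ge T_0+T_d\ge\frac{3e+1}{e+1}\mu-e\mu_1 .$$
Eliminating $\mu_1$ gives $L^n\ge\frac{2c}{c+1}\mu$ for $e=1$, and $L^n\ge\frac{7c}{3(c+2)}\mu$ for $e=2$. ∎

### 4.4. Case $c=2$

**Lemma 4.5.** *Let $Y$ be the normalization of a horizontal subvariety. Suppose that sections $y_1,\dots,y_s$ of weights $\nu_1\ge\dots\ge\nu_s$ are independent on $Y$.*

1. *If $\deg Y=2$, their linear combinations vanishing on a prime divisor of degree one form a space of dimension at most two.*
2. *If $\deg Y=1$, then $h(Y)\ge\sum\nu_i$. If $\deg Y=2$, then $h(Y)\ge2\sum_{i\ne2}\nu_i$.*

*Proof.* (1) Work on the geometric generic fibre, of dimension $m$. The moving part $N$ of the subsystem satisfies $L^{m-1}N\le1$. Suppose that it has three independent sections. If its image is a curve, then $L^{m-1}N\ge2$. Otherwise the Hodge index theorem gives $(L^{m-1}N)^2\ge2L^{m-2}N^2\ge2$. Both are impossible.

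(2) Cut by $y_1$, and use (2.1) and induction on $s$. If the horizontal divisor of $y_1$ is prime, then $y_2,\dots,y_s$ remain independent on it, by normality. Otherwise $\deg Y=2$, and the divisor is a sum of two possibly equal components of degree one. By (1), on each of them $y_2,\dots,y_s$ are independent after omitting at most one. ∎

**Proposition 4.6.** *If $c=2$ and $\kappa\ge0$, then*
$$L^n\ge\min\Bigl\{\lambda_n,\frac{3n+2}{2n+1}\Bigr\}\,\mu-\frac{2\kappa}{n-1}.$$
*The minimum equals $\lambda_n$ for $n\ge4$.*

*Proof.* If $e=2$ and $\rho=d$, then $T_0=2\mu$ and we are done. There remain cases (3) and (2) of Lemma 4.1.

**Step 1.** The image is a quadric.

Its equation $Q$ spans a line subbundle of $\operatorname{Sym}^2\mathcal V$, say of degree $w$, and $T_0=2\mu-w$. Each monomial $x_ix_j$ in $Q$ gives $w\le\mu_i+\mu_j$. Since $Q$ has rank at least three, we get $w\le2\mu_2$ and $w\le\mu_1+\mu_3$. Hence $w\le\frac23\mu$.

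Apply adjunction successively to $d-2$ general $\mathbb C$-linear combinations of the $x_i$, following the components through $Z$. By Lemma 4.1(3), we reach a variety that is transversally an $A_1$ cone along $Z$, with no boundary there.

A general combination of $x_1$ and $x_2$ has weight $\mu_2$ and cuts two distinct rulings on this cone. Indeed, a general member of a pencil of hyperplanes cuts $Q$ in a quadric of rank at least two. Two further adjunctions give a normal variety $Z'$, finite over $Z$ and of dimension $n-d$, with
$$K_{Z'/B}+\Theta\equiv dL-(\mu_2-\kappa)G,\qquad\Theta\ge0 .$$
By (2.2),
$$(n-1)\,h(Z)\ge\mu_2-\kappa. \tag{4.5}$$
Now (4.4) gives
$$L^n\ge T_0+2h(Z)\ge2\mu-w+\frac{w-2\kappa}{n-1}\ge\lambda_n\mu-\frac{2\kappa}{n-1}.$$

**Step 2.** The case $e=1$, apart from one configuration.

Apply adjunction to the $d-1$ parameters of Lemma 4.1(2). Their weights sum to at least $\mu-\mu_1$, so (2.2) gives $n\,h(Z)\ge\mu-\mu_1-\kappa$. By Lemma 4.3 and (4.4),
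$$L^n\ge T_0+T_d+T_{d-1}\ge\mu+\frac{n+1}n(\mu-\mu_1)-\frac\kappa n .$$
If also $L^n\ge\mu+\mu_1$, eliminating $\mu_1$ gives $(2n+1)L^n\ge(3n+2)\mu-\kappa$, which suffices.

Suppose that the horizontal divisor of $x_1$ is prime. Then Lemma 4.5 gives $L^n\ge2\mu-2\mu_3\ge\mu+\mu_1$.

Otherwise this divisor is $S_1+S_2$, with $\deg S_1=\deg S_2=1$. On $S_j$, the sections $x_2,\dots,x_d$ satisfy at most one linear relation. Let $i_j$ be the largest index occurring in it, or $d+1$ if there is none. Lemma 4.5 gives $L^n\ge2\mu-\mu_{i_1}-\mu_{i_2}$. This is at least $\mu+\mu_1$ unless $i_1=i_2=2$. In that case $x_2$ vanishes on both components, and independence forces $S_1=S_2$.

**Step 3.** The remaining configuration.

On $X_\eta$ we now have
$$\operatorname{div}(x_1)=2S,\qquad\operatorname{div}(x_2)=S+S',\qquad S'\ne S .$$
Hence $x_0=x_2^2/x_1$ is a regular section on $X_\eta$. Lemma 4.1(3) concerns only the generic fibre, so it applies to $x_0,\dots,x_d$. It gives a subvariety $Z_0$ of codimension $d$ and degree one, with completed local ring
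$$\mathbb K[[x_0,\dots,x_d]]/(x_0x_1-x_2^2).$$
In this model, $S=\{x_1=x_2=0\}$ and $S'=\{x_0=x_2=0\}$.

Put $\sigma=\mu_3+\dots+\mu_d$. Cutting $S$ by $x_3,\dots,x_d$ gives a subvariety $Y$ of degree one that contains $Z_0$ as a divisor. Cutting $S'$ by $x_1,x_3,\dots,x_d$ gives $Z_0$. Therefore
$$h(S)\ge\sigma+h(Y),\qquad h(S')\ge\mu_1+\sigma+h(Z_0).$$
Cutting $X$ by $x_1$ and by $x_2$, respectively, we obtain
$$L^n\ge2\mu_1+2\sigma+2h(Y),\qquad L^n\ge\mu_1+2\mu_2+2\sigma+h(Y)+h(Z_0). \tag{4.6}$$

Adjunction with $D_3,\dots,D_d,D_2$ gives, as in (4.5),
$$h(Z_0)\ge h_0:=\frac{\mu_2-\kappa}{n-1}.$$
Adjunction with $D_3,\dots,D_d,\frac12D_1$ gives
$$K_{Y^\nu/B}+\Theta\equiv(d-\tfrac12)L-(\sigma+\tfrac12\mu_1-\kappa)G .$$
Here $\Theta\ge\frac12Z_0$, because of the $A_1$ singularity. By (2.2), $(2n-1)h(Y)\ge\mu_1-2\kappa+h_0$. With $u=\mu_1-2\mu_2$, this reads $h(Y)\ge h_0+\frac u{2n-1}$.

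Substituting in (4.6), we get
$$L^n\ge4\mu_2+2h_0+2\sigma+\max\Bigl\{\bigl(2+\tfrac2{2n-1}\bigr)u,\ \bigl(1+\tfrac1{2n-1}\bigr)u\Bigr\}.$$
Since $1+\frac1{2n-1}\le\lambda_n\le2$, the right side is at least
$$4\mu_2+2h_0+\lambda_n(\sigma+u)=\lambda_n\mu-\frac{2\kappa}{n-1}.\qquad∎$$

### 4.5. Proof of main theorems

On a resolution of the general fibre, $(K+(n-2)L)\cdot L^{n-2}=(n-1)c$ is even, by Riemann–Roch. So $c$ is even when $n$ is even. Note also that $\lambda_n\le\frac{14}9$ for $n\ge4$. For $\kappa\ge0$, Propositions 4.4 and 4.6 therefore give
$$L^n\ge s\mu-\frac{2\kappa}{n-1}\qquad\text{whenever }c\ge2, \tag{4.7}$$
where $s=\lambda_n$ for even $n$, and $s=\min\{\frac75,\lambda_n\}>\frac{n+1}n$ for odd $n$.

*Proof of Theorems 1.1 and 1.2.* We may assume that $K_X^n\le\frac{14}9p_g$. Take the morphism of Proposition 3.1, with $L=K_X$, $\kappa=2$, and $\Delta$ a sum of $2g(B)$ fibres. Lemma 2.3 gives sections with $\mu\ge p_g-n-1$.

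For even $n$, (4.7) proves Theorem 1.2, since $\frac4{n-1}\le\lambda_n$. For odd $n$ and $c\ge2$, it gives $\varepsilon(X)>1$ once $p_g$ is large. For $c=1$, apply Proposition 4.2. Theorem 1.1(3) follows from Example A.1. ∎

*Proof of Theorem 1.3.* We may assume that $\deg f_*\omega_{X/B}>0$. Let $\mathcal E_j$ be the steps of its Harder–Narasimhan filtration that have positive minimal slope. Choose positive rational numbers $a_j$ slightly below these slopes.

After a base change, the divisors $a_jP$ are integral and the bundles $\mathcal E_j(-a_jP)$ are ample. By Campana and Flenner [CF], an ample bundle on a curve becomes a quotient of a sum of ample line bundles on a finite cover. On a further cover it is globally generated. So we obtain independent sections of the pullback of $K_{X/B}$ whose total weight, divided by the degree of the cover, is at least $\deg f_*\omega_{X/B}-\eta$. Here the rational number $\eta>0$ can be made arbitrarily small.

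Use the pullback of $L=K_{X/B}+\eta G$, with $\Delta=\eta G$ and $\kappa=0$. Apply (4.2) if $c=1$ and (4.7) otherwise, and let $\eta\to0$. Examples A.1 and A.2 attain equality. ∎

## Appendix A. Examples

We use weighted projective bundles over $B=\mathbb P^1$. A fibre coordinate of *degree* $a$ and *weight* $w$ is a section of $aH-wG$, and we use the same convention for equations. In an equation of weight $v$, a monomial of weight $w$ has a coefficient of degree $w-v$ on $\mathbb P^1$.

For coordinates of types $(a_i,w_i)$ and equations of types $(b_j,v_j)$, the complete intersections below satisfy
$$K_{X/B}=\Bigl(\sum b_j-\sum a_i\Bigr)H+\Bigl(\sum w_i-\sum v_j\Bigr)G,\qquad H^n=\frac{\prod b_j}{\prod a_i}\Bigl(\sum\frac{w_i}{a_i}-\sum\frac{v_j}{b_j}\Bigr).$$
Where the equations generate $2$-jets on the fibres, a dimension count shows that a general member has at worst nodes in every fibre.

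**Example A.1** (cf. [CL, CPi]). Let $n$ be odd, and fix $j\ge0$. Choose large integers $\mu,\beta$ with $n\beta=2\mu-4+j$. Take the following coordinates:

- $x_1,\dots,x_{n-1}$, of degree $1$, with integer weights $\mu_i$ that sum to $\mu$ and differ by at most one;
- $y$, of degree $2$ and weight $\beta$;
- $z$, of degree $n+2$ and weight $\gamma=\mu+\beta-2$.

Let $X$ be a general hypersurface of degree $2n+4$ and weight $2\gamma$. The coefficient of $z^2$ is constant, and that of $y^{n+2}$ has degree $j$. Since $\mu_i\ge\beta/2$, all monomials occur. So $X$ is quasi-smooth, and its only singularities are $j$ terminal points of type $\frac12(1,\dots,1)$. The class $K_X=H$ is ample, and
$$p_g(X)=\mu+n-1,\qquad K_X^n=\mu+\frac\beta2,\qquad\varepsilon(X)=\frac j2 .$$

For $j=0$, the fibres are smooth where all the $x_i$ vanish and at worst nodal elsewhere. So the family is stable, and
$$K_{X/B}^n=K_X^n+2n=\frac{n+1}n(\mu+2n-2)=\frac{n+1}n\deg f_*\omega_{X/B}.$$

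**Example A.2.** Let $n\ge4$ be even. Take coordinates $x_0,\dots,x_{n-1}$ of degree $1$, where $x_1$ has weight $2n-2$, $x_2$ has weight $n-1$, and the others have weight $0$. Add $y$, of degree and weight $2$, and $z$, of degree and weight $n+1$. Define $X$ by
$$x_0x_1=x_2^2,\qquad z^2=y^{n+1}+x_2^2y^2g+x_1^2\psi .$$
Here $g=x_0^{2n-4}+x_3^{2n-4}+\dots+x_{n-1}^{2n-4}$, and $\psi(x,y)$ is general of degree $2n$ and weight $6-2n$. All monomials occur in $\psi$.

The class $K_{X/B}=H$ is Cartier, nef and $f$-ample, and
$$K_{X/B}^n=4n-2,\qquad\deg f_*\omega_{X/B}=3n-3 .$$

We check that every fibre is normal and lc. Where $x_1\ne0$, the fibres have at worst nodes. Near $x_1=0$, work on the punctured affine cone, and pass to the cover $x_1=u^2$, $x_2=uv$, $x_0=v^2$, which is étale in codimension one. The equation becomes
$$z^2=y^{n+1}+u^2v^2y^2g+u^4\psi .$$
This is smooth where $u=0$ and $y\ne0$, so the fibres are normal.

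Along $u=y=0$, give $u$ and $y$ the orders $5$ and $4$. The branch equation then has initial form $u^2v^2y^2g$. Where $(v,x_3,\dots,x_{n-1})\ne0$, half the divisor of this form has simple normal crossings and coefficients at most one. By semicontinuity of log canonical thresholds, half the branch divisor is lc, and hence so is the fibre. The family is therefore KSB-stable, and its slope is $\lambda_n$.
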